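\documentclass{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[allcolors=blue,colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Pu}{\mathcal{M}^+}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\osc}{osc}

\begin{document}
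\title[Global second order estimates beyond the Cordes range]
{Global second order regularity of $p$-harmonic functions beyond the Cordes range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $p$-harmonic function with boundary values in $W^{1,p}\cap W^{2,2}$ is known to lie in $W^{2,2}$ up to the boundary when $1<p<3+\frac2{n-2}$. We prove this for all $1<p<\infty$ when $n=3$, and past the endpoint $3+\frac2{n-2}$ in every dimension, in domains that need not have weak curvatures. For $n=4$ the global result is equivalent to the local one. For $n\geq5$ it is false in every smooth domain when $p$ is large; for $n\geq6$ it fails as soon as $p\geq3+\frac6{n-4}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Om\subset\Rn$, $n\geq3$, be a bounded Lipschitz domain and let $1<p<\infty$. Given $\varphi\in W^{1,p}(\Om)$, we write $u=u_\varphi$ for the minimizer of $\int_\Om|Dv|^p\,dx$ in $\varphi+W^{1,p}_0(\Om)$. It is the weak solution of
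\begin{equation}\label{eq:D}
\begin{cases}
\diverg(|Du|^{p-2}Du)=0&\text{in }\Om,\\
u=\varphi&\text{on }\partial\Om.
\end{cases}
\end{equation}
We ask for which $n$ and $p$ the function $u$ inherits $W^{2,2}$-regularity from $\varphi$.

The local counterpart of this question concerns the statement
\begin{equation}\label{eq:local}
\text{every $p$-harmonic function in an open subset of $\Rn$ belongs to }W^{2,2}_\loc.
\end{equation}
Manfredi and Weitsman \cite{MW} proved \eqref{eq:local} in the Cordes range
$$1<p<p_n:=3+\frac{2}{n-2}.$$
Recently Kim \cite{Kim1} extended it to $p<p_n+\delta_n$ with an explicit $\delta_n>0$. For $n=3$ it holds for all $p$. This goes back to a level surface argument in an unrefereed manuscript of Jin, which we know through \cite{Kim1,Kim2}, and a stronger version is in \cite{Kim2}. As far as we know, \eqref{eq:local} is open for $n\geq4$ and large $p$.

Global second order estimates under homogeneous boundary conditions can be found in \cite{CM18,CM19,ACCFM,MPZ,MMS}. For problem \eqref{eq:D}, the best result we know is that of Haarala and Sarsa \cite[Theorem 1.1]{HS}. They prove
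\begin{equation}\label{eq:main}
\|Du\|_{W^{1,2}(\Om)}\leq C\big(\|D\varphi\|_{W^{1,2}(\Om)}+\|D\varphi\|_{L^p(\Om)}\big)
\end{equation}
for $1<p<p_n$, provided that $\partial\Om\in W^{2,1}$ and that $\lim_{r\to0}\mathcal K_\Om(r)$ is small. Here
$$\mathcal K_\Om(r)=\sup_{x\in\partial\Om}\ \sup_{E\subset\partial\Om\cap B_r(x)}\frac{\int_E|\mathcal B|\,d\mathcal H^{n-1}}{\operatorname{cap}_{B_1(x)}(E)}$$
is the quantity of Cianchi and Maz'ya \cite{CM19}, and $\mathcal B$ is the second fundamental form.

We work with a weaker assumption on the boundary. It is modelled on the multiplier condition of Maz'ya and Shaposhnikova for linear equations \cite[Chapter 14]{MS}. For a Lipschitz function $\psi\colon\R^{n-1}\to\R$ put
$$\beta_\psi(z,r):=\inf_{m\text{ affine}}\frac1r\fint_{B'_r(z)}|\psi-m|.$$

\begin{definition}\label{def:adm}
Let $L\geq1$ and $\kappa>0$. The domain $\Om$ is \emph{$(L,\kappa)$-admissible} if near each boundary point, in orthonormal coordinates centered at that point, $\Om=\{x_n>\psi(x')\}$, where $\psi$ is $L$-Lipschitz and, for some $R>0$,
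\begin{equation}\label{eq:adm}
\int_{\Rn_+}\frac{\beta_\psi(z,r)^2}{r^2}f(z,r)^2\,dz\,dr\leq\kappa^2\int_{\Rn_+}|Df|^2\,dz\,dr
\end{equation}
for all Lipschitz functions $f$ that vanish when $|z|+r\geq R$.
\end{definition}

By Lemma \ref{lem:examples}, the domains of \cite{HS} are admissible with small $\kappa$. So are all $C^{1,\alpha}$-domains with $\alpha>\frac12$, whose boundaries need not belong to $W^{2,1}$. Our first theorem is the following.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $L\geq1$. There is $\epsilon_0=\epsilon_0(n,L)>0$ with the following property. Assume one of the conditions
\begin{itemize}
\item[(i)] $n=3$ and $1<p<\infty$;
\item[(ii)] $n\geq4$ and $1<p<p_n+\epsilon_0$;
\item[(iii)] $n=4$ and \eqref{eq:local} holds for the exponent $p$.
\end{itemize}
Then there is $\kappa_0=\kappa_0(n,p,L)>0$ such that for every $(L,\kappa_0)$-admissible domain $\Om$ and every $\varphi\in W^{1,p}(\Om)\cap W^{2,2}(\Om)$ we have $u_\varphi\in W^{2,2}(\Om)$, and \eqref{eq:main} holds with $C=C(n,p,\Om)$.
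\end{theorem}

For $n=3$ the range of \cite{HS} was $p<5$, and in this dimension the term $\|D\varphi\|_{L^p}$ can even be dropped (Remark \ref{rem:three}). For $n=4$ the condition in (iii) is also necessary (Remark \ref{rem:converse}).

One might hope that \eqref{eq:main} holds for all $n$ and $p$. Our second theorem disproves this. Set
$$\bar p_5:=43\qquad\text{and}\qquad\bar p_n:=3+\frac{6}{n-4}\quad\text{for }n\geq6.$$

\begin{theorem}\label{thm:counter}
Let $n\geq5$ and $\bar p_n\leq p\leq s<\infty$, and let $\Om\subset\Rn$ be any bounded smooth domain. Then $u_\varphi\notin W^{2,2}(\Om)$ for all $\varphi$ in a dense $G_\delta$ subset of $W^{1,s}(\Om)\cap W^{2,2}(\Om)$.
\end{theorem}

Consequently, \eqref{eq:main} holds in the unit ball of every dimension if and only if $p\leq3$. For $n\geq6$ the first exponent at which it fails lies in $(3+\frac2{n-2},3+\frac6{n-4}]$. The Cordes bound is therefore never optimal, but its distance from $3$ has the correct order. Two questions remain open. We do not find the exact threshold for $n\geq5$, and our $\epsilon_0$ is not explicit. For $n=4$ we reduce the full range to \eqref{eq:local}, but we do not prove \eqref{eq:local}.

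Let us describe the proofs. The argument of \cite{HS} rests on the pointwise positivity of the null Lagrangian
$$F(D^2u):=|D^2u|^2-(\Delta u)^2=\diverg(D^2u\,Du-\Delta u\,Du),$$
which is lost at $p=p_n$. We compare instead the Hessian energy at different distances from the boundary. A blow-up leads to solutions in a half-ball that have affine boundary values and finite weighted energy $\int|D^2v|^2x_n^\sigma$. If $n\leq4$, such solutions have no boundary singularities. Their energy in any number $N$ of dyadic layers is then bounded independently of $N$, and averaging over scales gains a factor $1/N$. If $p$ is near $p_n$, we use that equality in Cordes' inequality forces a very rigid form of the solution. Rigidity of a related kind is behind Kim's local theorem \cite{Kim1}. If $n\geq5$ and $p$ is large, the effect of a small bump in the boundary data decays too slowly to be compatible with $W^{2,2}$. Using many bumps gives Theorem \ref{thm:counter}.

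Section \ref{sec:cordes} treats Cordes' inequality at the endpoint, and Section \ref{sec:flat} contains the interior and flat boundary estimates. The boundary condition is studied in Section \ref{sec:bdry}. We prove an a priori estimate in Section \ref{sec:reg} and the two theorems in Sections \ref{sec:proof} and \ref{sec:counter}.

We write $x=(x',x_n)$, $B_r^+=B_r\cap\{x_n>0\}$, and $B'_r$ for balls in $\R^{n-1}$. Matrices carry the Hilbert--Schmidt norm. We use without further comment the interior and boundary $C^{1,\alpha}$-estimates \cite{DiB,Tol,Lie} for
\begin{equation}\label{eq:reg}
\diverg\big((|Du|^2+\mu^2)^{\frac{p-2}2}Du\big)=0,
\end{equation}
which are uniform for bounded $\mu\geq0$ and for $p$ in compact sets. We also use Schauder theory, by which solutions with $\mu>0$ are smooth up to any smooth boundary portion carrying smooth data.

\section{Cordes' inequality at the endpoint}\label{sec:cordes}

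For a symmetric matrix $M$ and a vector $e$ with $|e|\leq1$, let $F(M)=|M|^2-(\tr M)^2$ and
$$G(M,e):=|e|^2\dist\big(M,\operatorname{span}\{I,e\otimes e\}\big)^2+(1-|e|^2)|M|^2.$$
The function $G$ is continuous and nonnegative.

\begin{lemma}\label{lem:cordes}
Suppose that $\tr M+(p-2)\la Me,e\ra=0$. If $1<p<p_n$, then $|M|^2\leq C(n,p)F(M)$. If $p_n\leq p\leq p_n+1$, then
$$G(M,e)\leq C(n)\big(F(M)+(p-p_n)|M|^2\big).$$
\end{lemma}

\begin{proof}
Write $e=|e|\nu$ with $|\nu|=1$, and put $q=2+(p-2)|e|^2$, $a=\la M\nu,\nu\ra$ and $d=\dist(M,\operatorname{span}\{I,\nu\otimes\nu\})$. The trace of $M$ on $\nu^\perp$ equals $-(q-1)a$. Hence
$$|M|^2=d^2+\Big(1+\frac{(q-1)^2}{n-1}\Big)a^2,\qquad F(M)=d^2+\frac{n-2}{n-1}(q-1)(p_n-q)a^2.$$
The first claim follows since $q$ lies between $2$ and $p$. The second follows from $p_n-q=(p-2)(1-|e|^2)-(p-p_n)$.
\end{proof}

For blow-up arguments we need a class of equations that is stable under subtraction of affine functions.

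\begin{definition}
Let $p\geq2$. A \emph{solution} in an open set $D$ is a function $v$ together with data of one of the following two types.
\begin{itemize}
\item[(a)] A vector $\xi$ and a number $\mu\geq0$ such that $u=v+\la\xi,x\ra$ is a weak solution of \eqref{eq:reg}. We put $Z=\{|Du|^2+\mu^2=0\}$, and $e=Du/\sqrt{|Du|^2+\mu^2}$ outside $Z$.
\item[(b)] A constant vector $e$ with $|e|\leq1$ such that \eqref{eq:nondiv} below holds. We put $Z=\emptyset$.
\end{itemize}
\end{definition}

In both cases $v$ is smooth outside $Z$, where it satisfies
\begin{equation}\label{eq:nondiv}
\Delta v+(p-2)\la D^2v\,e,e\ra=0.
\end{equation}
The class is invariant under rigid motions, dilations, multiplication by positive constants and addition of affine functions. If $D$ is a half-ball or a box with a side on $\{x_n=0\}$, we say that $v$ \emph{vanishes on the flat side} if it is locally Lipschitz up to that side and equals zero there.

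Let $\Pu(M)=\sup\{\tr(AM):I\leq A\leq(p-1)I\}$. Then $\Pu(\pm D^2v)\geq0$ in the viscosity sense; for $\mu=0$ this follows by letting $\mu\to0$ in \eqref{eq:reg}. So the local maximum principle \cite[Theorem 4.8]{CC} bounds $|v|$ locally by its $L^2$-norm. If $v$ vanishes on the flat side, this holds up to that side, because the zero extension of $|v|$ is a subsolution.

\begin{lemma}\label{lem:compact}
Let $v_j$ be solutions in $D$ with exponents $p_j\to p$, bounded in $L^2(D)$. A subsequence converges in $C^1_\loc$ to a solution $v$ with exponent $p$. Outside the set $Z$ of the limit, $v_j\to v$ in $C^2_\loc$ and $e_j\to e$ in $C^1_\loc$. If the $v_j$ vanish on the flat side, all this holds up to that side.
\end{lemma}

\begin{proof}
The $v_j$ are locally uniformly bounded. For type (b) the claim is classical, so suppose that they are of type (a), and put $\zeta_j=(\xi_j,\mu_j)$.

If $\zeta_j$ is bounded, the $C^{1,\alpha}$-estimates give a limit of type (a). Outside $Z$ the fields $e_j$ are then locally bounded in $C^\alpha$, and we apply Schauder estimates to \eqref{eq:nondiv}.

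Otherwise we may assume that $|\zeta_j|\to\infty$ and $\zeta_j/|\zeta_j|\to(e,\mu)$. The functions $u_j/|\zeta_j|$ solve \eqref{eq:reg} with parameter $\mu_j/|\zeta_j|$. They converge locally uniformly to $\la e,x\ra$ and are locally bounded in $C^{1,\alpha}$. Thus $e_j\to e$ in $C^{\alpha/2}_\loc$. Schauder estimates give $C^2_\loc$-convergence to a solution of type (b), and $|De_j|\leq C|D^2v_j|/|\zeta_j|\to0$ locally.
\end{proof}

In particular, solutions satisfy an interior gradient estimate that does not depend on $\xi$ and $\mu$.

\begin{lemma}\label{lem:rigid}
Let $v$ be a solution in a convex open set $D$ with $G(D^2v,e)=0$ outside $Z$. Then $v$ is smooth in $D$. If the trace of $v$ on an open piece of a hyperplane in $\partial D$ is affine, then $v$ is affine.
\end{lemma}

\begin{proof}
If $|e|<1$, then $D^2v=0$. Otherwise $|e|\equiv1$, and \eqref{eq:nondiv} gives
$$D^2v=c(x)\Big(I-\frac{n+p-2}{p-1}\,e\otimes e\Big).$$
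The matrix in parentheses is invertible.

For type (b), the symmetry of third derivatives shows that $c$ is constant. A nondegenerate quadratic form does not vanish on a hyperplane when $n\geq3$. So an affine trace forces $c=0$.

For type (a) we have $\mu=0$, and we may assume that $u$ is not constant. Consider a component of $D\setminus Z$. There $De=k(I-e\otimes e)$ with $k=c/|Du|$. The symmetry of the second derivatives of $e$ yields $Dk=-k^2e$, as $I-e\otimes e$ has rank at least two. Hence either $k\equiv0$ and $u$ is affine, or $k$ never vanishes and $x-e/k$ is a constant $x_0$. In the latter case $D\log|Du|=-\frac{n-1}{p-1}ke$, so that
$$Du=C(x-x_0)|x-x_0|^{-1-\frac{n-1}{p-1}},\qquad C\neq0.$$
In neither case does $Du$ tend to zero at a finite point, so the component is all of $D$. Finally, a strictly monotone analytic function of $|x-x_0|$ is not affine on any open piece of a hyperplane.
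\end{proof}

\section{Interior and flat boundary estimates}\label{sec:flat}

We begin with the known local result in dimension three, and include a proof for completeness. The use of the theorems of Gauss--Bonnet and Fenchel is due to Jin, see \cite[Section 5]{Kim2}. Compare also the level set method of Stern \cite{Stern}.

\begin{lemma}\label{lem:three}
If $n=3$ and $p\geq2$, then \eqref{eq:local} holds.
\end{lemma}

\begin{proof}
By approximation it suffices to prove $\int_{B_{1/2}}|D^2u|^2\leq C(p)\Lambda^2$ for a solution $u\in C^\infty(\overline B_1)$ of \eqref{eq:reg} with $\mu>0$, where $\Lambda=\sup_{B_1}|Du|$.

Put $M=D^2u$, $w=|Du|$ and $w_\delta=\sqrt{w^2+\delta}$. Where $w>0$, define $\nu$, $q$ and $a$ as in the proof of Lemma \ref{lem:cordes}, let $K$ be the Gauss curvature of the level surface, and set $P=|M\nu-a\nu|^2+(q-1)a^2$. Then $F(M)=2P-2w^2K$, and therefore
$$\diverg\frac{M\,Du-\Delta u\,Du}{w_\delta}=\frac{2P-2w^2K}{w_\delta}-\frac{w^2P}{w_\delta^3}\geq\frac{P-2w^2K}{w_\delta}.$$
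Where $w=0$, the divergence equals $|M|^2/w_\delta\geq0$. Since $2w^2K\leq\frac12(q-1)^2a^2$, we have $P-2w^2K\geq0$ when $q\leq3$, which is the case when $w$ is small. So Fatou's lemma and the coarea formula apply. With $\Sigma_t=\{u=t\}\cap\overline B_r$ and $r<1$ they give
\begin{equation}\label{eq:coarea}
\int_\R\int_{\Sigma_t}\Big(\frac P{w^2}-2K\Big)\,d\mathcal H^2\,dt\leq C\int_{\partial B_r}|M|.
\end{equation}

For almost every $t$, the set $\Sigma_t$ is a compact surface meeting $\partial B_r$ transversally. It has no closed component, by the maximum principle. Hence $\chi(\Sigma_t)$ is at most the number of boundary curves. By Fenchel's theorem each of them has total curvature at least $2\pi$. The Gauss--Bonnet theorem now gives $\int_{\Sigma_t}K\leq2\int_{\partial\Sigma_t}k$, where $k$ is the curvature of $\partial\Sigma_t$ as a space curve.

If $\vartheta$ is the angle between $\Sigma_t$ and the sphere, then $k\sin\vartheta\leq|M|/w+1/r$. The gradient of $u$ along the sphere has length $w\sin\vartheta$. By the coarea formula on $\partial B_r$ and \eqref{eq:coarea},
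$$\int_{B_r\cap\{w>0\}}\frac Pw\leq C\int_{\partial B_r}\Big(|M|+\frac wr\Big).$$
As $(\Delta u)^2\leq CP$, we get $\int_{B_r}(\Delta u)^2\leq C\Lambda\int_{\partial B_r}(|M|+\Lambda)$ for $\frac12<r<1$. Let $\eta$ be a radially decreasing cutoff in $B_1$ that equals one on $B_{1/2}$. Integrate the last bound against $-(\eta^2)'(r)\,dr$, and add the inequality $\int\eta^2F(M)\leq C\Lambda\int\eta|M|$, which comes from an integration by parts. We obtain $\int\eta^2|M|^2\leq C\Lambda\int\eta|M|+C\Lambda^2$, and the claim follows.
\end{proof}

From now on we treat two situations in parallel.
\begin{itemize}
\item \emph{Case I:} $n\in\{3,4\}$, $p\geq2$ and \eqref{eq:local} holds. We put $g:=0$.
\item \emph{Case II:} $p_n\leq p\leq p_n+1$. We put $g:=G(D^2v,e)$ outside $Z$ and $g:=0$ on $Z$. In this case constants do not depend on $p$.
\end{itemize}

In Case I every solution belongs to $W^{2,2}_\loc$. This remains true up to a flat side on which it vanishes. Indeed, for type (b), and for type (a) with $(\xi',\mu)\neq0$, the set $Z$ does not reach that side and Schauder theory applies. If $(\xi',\mu)=0$, the odd reflection of $u$ is $p$-harmonic.

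The next lemma turns this qualitative information into a uniform estimate. A principle in the same spirit, for H\"older estimates, appears in \cite{STU}.

\begin{lemma}\label{lem:tree}
In both cases, every solution in $B_2$ satisfies
\begin{equation}\label{eq:interior}
\int_{B_1\setminus Z}|D^2v|^2\leq C\int_{B_2}(v^2+g).
\end{equation}
In Case I, every solution in $B_2^+$ that vanishes on the flat side satisfies
\begin{equation}\label{eq:flat}
\int_{B_1^+}|D^2v|^2\leq C\int_{B_2^+}v^2.
\end{equation}
\end{lemma}

\begin{proof}
For a dyadic cube $Q$ of side $\ell$, let $Q^*$ be the interior of $3Q$, and set
$$E(Q)=\ell^{-4}\inf_{m\text{ affine}}\int_{Q^*}|v-m|^2,\qquad g_N(Q)=\int_{Q^*\cap\{1/N<\ell|De|<N\}}g.$$
For \eqref{eq:flat} we use cubes in the upper half-space. If such a cube touches $\{x_n=0\}$, we intersect $Q^*$ with the half-space and allow only $m=tx_n$. In all cases $E(Q)\leq C\int_{Q^*}|D^2v|^2$ for $v\in W^{2,2}(Q^*)$, by Poincar\'e's inequality. Integrals of $|D^2v|^2$ below are taken outside $Z$. This makes no difference when $v\in W^{2,2}_\loc$, since then $D^2v=0$ a.e.\ on $Z$.

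\underline{Step 1}: We claim that there is $N\geq2$ with the following property. For every $Q$ and every solution in $Q^*$ there is a family $\cF$ of subcubes of $Q$, all of one generation $k\in\{1,\dots,N\}$, such that
\begin{equation}\label{eq:step}
\sum_{Q'\in\cF}E(Q')\leq\tfrac12E(Q)+Ng_N(Q),\qquad\int_{Q\setminus\bigcup\cF}|D^2v|^2\leq NE(Q).
\end{equation}
If $E(Q)=0$, take $\cF=\emptyset$. Suppose that the claim fails for $N=j$ and a solution $v_j$. We may assume that $Q$ is a fixed unit cube and that $E(Q)=\int_{Q^*}v_j^2=1$. Let $v$ be a limit given by Lemma \ref{lem:compact}.

Suppose first that $v\in W^{2,2}_\loc$, up to the flat side if there is one. This is always so in Case I. Let $\cF$ consist of the subcubes of generation $k$ whose closures meet $Z$. For the function $v$,
$$\sum_{Q'\in\cF}E(Q')\leq C\int_{\{\dist(x,Z\cap\overline Q)<C2^{-k}\}}|D^2v|^2\longrightarrow0\quad\text{as }k\to\infty.$$
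Fix $k$ so that the sum is below $\frac14$. Then it is below $\frac12$ for $v_j$ with $j$ large. On the remaining cubes $v_j\to v$ in $C^2$. So \eqref{eq:step} holds for large $j$, a contradiction.

Otherwise we are in Case II, and $v$ is of type (a) with $\mu=0$. By Lemma \ref{lem:rigid}, $g>0$ at some point of $Q^*\setminus Z$. At this point $De\neq0$, because $De=0$ together with \eqref{eq:nondiv} would give $D^2v=0$. Hence $g_j(Q)\geq c>0$ for $v_j$ with $j$ large. Let $\cF$ consist of all children of $Q$. Then $\sum_\cF E(Q')\leq C\leq jc$, and again \eqref{eq:step} holds.

\underline{Step 2}: Start from $\cF_0=\{Q_0\}$, and obtain $\cF_{i+1}$ by applying Step 1 to each cube of $\cF_i$. Put $S_i=\sum_{\cF_i}E(Q)$. Each point contributes to $g_N(Q)$ for at most $C\log N$ dyadic cubes. Summing the first inequality in \eqref{eq:step}, we find
$$\sum_iS_i\leq2E(Q_0)+C\int_{Q_0^*}g.$$
We may assume that the right side is finite. By the second inequality, the integral of $|D^2v|^2$ over $Q_0\setminus X$ is at most $N\sum_iS_i$, where $X=\bigcap_i\bigcup\cF_i$. If $x\in X\setminus Z$ and $x\in Q_i\in\cF_i$, Taylor's formula gives $|D^2v(x)|^2\leq C\liminf_iE(Q_i)/|Q_i|$. By Fatou's lemma $\int_{X\setminus Z}|D^2v|^2\leq C\liminf_iS_i=0$. Covering $B_1$ or $B_1^+$ by finitely many small cubes $Q_0$ finishes the proof.
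\end{proof}

The restriction $n\leq4$ in Case I comes from the following removability lemma, which needs a Sobolev exponent close to $n$. Barriers like the one in its proof go back to Miller \cite{Mil}.

\begin{lemma}\label{lem:remove}
Let $p\geq2$. There is $\gamma=\gamma(n,p)\in(n-1,n)$ such that every solution $v\in W^{1,\gamma}(B_2^+)$ with zero trace on $\{x_n=0\}$ is Lipschitz in $B^+_{1/4}$, with constant at most $C(n,p)\|v\|_{W^{1,\gamma}(B_2^+)}$.
\end{lemma}

\begin{proof}
Let $t=x_n/|x|$. On the closed upper unit hemisphere,
$$\Pu\big(D^2(2-\exp(-kt))\big)\leq k\exp(-kt)\big(\Pu(D^2t)-k|Dt|^2\big).$$
There $Dt$ vanishes only at the pole, where $\Pu(D^2t)=1-n$. So the right side is negative for large $k$. Consequently, for some small $\lambda\in(0,1)$, the function
$$\Phi(x)=|x|^{-\lambda}\big(2-\exp(-kt)\big)$$
satisfies $\Pu(D^2\Phi)<0$ in $\Rn_+$, and $1\leq|x|^\lambda\Phi\leq2$. Put $\gamma=n-\lambda/2$. We also use
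$$\Psi(x)=C\big(1-\exp(-k(|x|^2+2x_n))\big).$$
For large $k$ and $C$ we have $\Pu(D^2\Psi)<0$ and $\Psi\geq0$ in $\Rn_+$, and $\Psi\geq1$ where $|x|\geq\frac12$.

Normalize $\|v\|_{W^{1,\gamma}}=1$. Since $\gamma>n-1$, Morrey's inequality on hemispheres gives $\rho\in(\frac12,\frac34)$ with $|v|\leq C$ on $\partial B_\rho\cap\Rn_+$. For small $\tau$, cover $B_{3/4}\cap\{x_n=\tau\}$ by balls of radius $\tau/4$ with centers $(z_i,\tau)$, whose doubles have bounded overlap. Let $c_i$ be the supremum of $|v|$ on the $i$th ball. The local maximum principle and the zero trace give
$$\sum_ic_i^\gamma\leq C\tau^{-n}\int_{B_1^+\cap\{x_n<2\tau\}}|v|^\gamma\leq C\tau^{\gamma-n}.$$
For $\epsilon>0$, comparison in $B_\rho\cap\{x_n>\tau\}$ yields
$$|v(x)|\leq\epsilon+C\Psi(x)+\sum_{c_i>\epsilon}c_i(2\tau)^\lambda\,\Phi\big(x-(z_i,0)\big).$$
The sum is at most $Cx_n^{-\lambda}\epsilon^{1-\gamma}\tau^{\lambda/2}$. Letting $\tau\to0$ and then $\epsilon\to0$, we get $|v(0,x_n)|\leq Cx_n$ for $x_n<\frac12$. The same argument with other centers gives $|v|\leq Cx_n$ in $B_{1/2}^+$. The interior gradient estimate completes the proof.
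\end{proof}

\section{The boundary condition and a boundary identity}\label{sec:bdry}

\begin{lemma}\label{lem:examples}
A bounded $C^{1,\alpha}$-domain with $\alpha>\frac12$ is $(1,\kappa)$-admissible for every $\kappa>0$. A bounded domain with Lipschitz constant at most $L$ and $\partial\Om\in W^{2,1}$ is $(L,\kappa)$-admissible whenever $\kappa>C\lim_{r\to0}\mathcal K_\Om(r)$, where $C=C(n,L,\operatorname{diam}\Om)$.
\end{lemma}

\begin{proof}
In the first case $\beta_\psi\leq Cr^\alpha$ and $f(z,r)^2\leq R\int_0^R|Df(z,t)|^2dt$. So \eqref{eq:adm} holds with $\kappa=CR^\alpha$.

In the second case, fix a small $r_0$. By \cite[Lemma 3.5]{CM19}, also stated as \cite[Lemma 5.1]{HS},
$$\int_{\partial\Om}f^2|\mathcal B|\,d\mathcal H^{n-1}\leq C\mathcal K_\Om(r_0)\int_\Om|Df|^2$$
for $f$ supported in a ball of radius $r_0$ about a boundary point. Let $\omega$ be the measure $|D^2\psi|\,dz$ on $B'_R\times\{0\}$, with $R$ much smaller than $r_0$. We have $|D^2\psi|\leq C(L)|\mathcal B|$. Flattening the boundary, and removing a cutoff by Hardy's inequality, we obtain
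$$\int f^2\,d\omega\leq A\int_{\Rn}|Df|^2\quad\text{for all }f\in C_0^\infty(\Rn),\qquad A=C\mathcal K_\Om(r_0).$$
By a theorem of Maz'ya and Verbitsky \cite[Theorem 2.1]{MV}, this inequality implies
$$\int_{\Rn}(I_1\omega)^2f^2\leq C(n)A^2\int_{\Rn}|Df|^2,\qquad I_1\omega(x):=\int|x-y|^{1-n}\,d\omega(y).$$
For $|z|+r<R$, Poincar\'e's inequality gives
$$\beta_\psi(z,r)/r\leq Cr^{1-n}\omega(B'_r(z))\leq CI_1\omega(z,r).$$
Now \eqref{eq:adm} follows by even reflection of $f$.
\end{proof}

We record three elementary properties of \eqref{eq:adm}. First, it is invariant under translations and dilations, with the obvious change of $R$. Second, we have $\beta_\psi(z,r)\leq C\beta_\psi(z',r')$ if $|z'-z|<r$ and $2r\leq r'\leq4r$. Testing \eqref{eq:adm} with a bump function therefore gives
\begin{equation}\label{eq:small}
\beta_\psi(z,r)\leq C\kappa\quad\text{if }|z|+6r\leq R.
\end{equation}
Third, let $\psi_\tau=\psi*\varrho_\tau$, where $\varrho_\tau$ is a standard mollifier supported in $B'_\tau$. Since $\beta_\psi(z,r)$ is a seminorm in $\psi$, Jensen's inequality shows that $\psi_\tau$ satisfies \eqref{eq:adm} with the same $\kappa$ and with $R-\tau$ in place of $R$.

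In the rest of this section and in the next one, $\psi$ is smooth and $L$-Lipschitz, $\psi(0)=0$, and $\Gamma$ is the graph of $\psi$. We write
$$y=x_n-\psi(x'),\qquad T(z,r)=\{x:|x'-z|<r,\ 0<y<r\},\qquad T_r=T(0,r).$$
The next lemma replaces the curvature estimate used in \cite{HS}.

\begin{lemma}\label{lem:null}
Let \eqref{eq:adm} hold with $\kappa\leq1$. Let $V$ be smooth in $\{y\geq0\}$ and vanish on $\Gamma$ and for $|x'|+y\geq R$. Then
$$\Big|\int_{\{y>0\}}F(D^2V)\Big|\leq C(n,L)\,\kappa\int_{\{y>0\}}|D^2V|^2.$$
\end{lemma}

\begin{proof}
Extend the outer unit normal of $\Gamma$ by
$$\nn(x)=\frac{(D\psi_y(x'),-1)}{\sqrt{1+|D\psi_y(x')|^2}}.$$
The derivatives of $D\psi_r(z)$ in $(z,r)$ are convolutions of $\psi$ with kernels of size $r^{-n-1}$ that are supported in $B'_r$ and annihilate affine functions. Hence $|D\nn|\leq C\beta_\psi(x',y)/y$.

Put $f=|DV|$. As $DV$ is normal to $\Gamma$, the divergence theorem gives the classical identity $\int F(D^2V)=-\int_\Gamma f^2\diverg\nn$, see \cite[Section 3.1.1]{Gri}. The field $Y=(\diverg\nn)\nn-(D\nn)\nn$ satisfies $\la Y,\nn\ra=\diverg\nn$ and $\diverg Y=(\diverg\nn)^2-\tr\big((D\nn)^2\big)$. Therefore
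$$\Big|\int_\Gamma f^2\diverg\nn\Big|=\Big|\int\diverg(f^2Y)\Big|\leq C\int\big(|D\nn|^2f^2+|D\nn|f|Df|\big)\leq C\kappa\int|Df|^2,$$
where we used \eqref{eq:adm} in the variables $(x',y)$.
\end{proof}

\section{Regularized case}\label{sec:reg}

We first fix $\sigma\in(0,1)$. In Case II take $\sigma=\frac12$. In Case I let $\gamma$ be as in Lemma \ref{lem:remove} and put $s=n\gamma/(n+\gamma)$. Since $n\leq4$, we have $1<s<2$, and we choose $\sigma<2/s-1$.

Let $W=T_1\cap\{y>\frac12\}$. For a function $v$ on $T_1$, let $\ell_v$ be the affine function such that $v-\ell_v$ and $Dv-D\ell_v$ have mean zero on $W$. Put
$$A(v)=\int_{T_1}|D^2v|^2y^\sigma,\qquad\dev(v)=\inf_{m\text{ affine}}\fint_{B_1'}\big|(v-\ell_v)(z,\psi(z))-m(z)\big|\,dz.$$
Poincar\'e's inequality on $W$ and Hardy's inequality in $y$ give
\begin{equation}\label{eq:poincare}
\|v-\ell_v\|^2_{W^{1,2}(T_1)}\leq CA(v).
\end{equation}
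In Case I, H\"older's inequality gives $\|D^2v\|^2_{L^s(T_1)}\leq CA(v)$. By Sobolev's inequality we then also have
\begin{equation}\label{eq:sobolev}
\|v-\ell_v\|^2_{W^{1,\gamma}(T_1)}\leq CA(v).
\end{equation}
For a small $\theta=\theta(L)>0$, to be fixed in the next proof, define
$$\Lambda_N=\{|x'|<\theta,\ 2^{-N}\theta<y<\theta\}.$$
The point of the following lemma is that $C_0$ does not depend on $N$.

\begin{lemma}\label{lem:layers}
In both cases there is a constant $C_0$ with the following property. For every $N\geq1$ there is $\delta>0$ such that if $\beta_\psi(0,1)\leq\delta$ and $v\in C^\infty(\overline T_1)$ is a solution, then
$$\int_{\Lambda_N}|D^2v|^2\leq C_0A(v)+\frac1\delta\Big(\dev(v)^2+\int_{T_1}g\,y^\sigma\Big).$$
\end{lemma}

\begin{proof}
Fix $C_0\geq1$ and $N$. Suppose that the inequality fails for $\delta=1/j$, with $\psi_j$ and $v_j$. We normalize $\ell_{v_j}=0$ and $\int_{\Lambda_N}|D^2v_j|^2=1$. Then
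$$A(v_j)\leq1/C_0,\qquad\dev(v_j)\to0,\qquad\int_{T_1}g_j\,y^\sigma\to0,$$
where $g_j$ is the function $g$ associated with $v_j$.

Along a subsequence, $\psi_j$ converges uniformly on $B_1'$ to a linear function. By \eqref{eq:poincare} and Lemma \ref{lem:compact}, $v_j$ converges locally to a solution $v$ in the limiting box $T_1$. We have $A(v)\leq1/C_0$ and $\ell_v=0$. In the variables $(x',y)$ the $v_j$ are bounded in $W^{1,2}$, so their traces on $\{y=0\}$ converge in $L^2$. Hence the trace of $v$ is an affine function $m(x')$, and its coefficients are bounded by $CC_0^{-1/2}$.

Cover the closure of the limiting set $\Lambda_N$ by finitely many open balls $B$, of radii $r_B$ comparable to their distances from $\{y=0\}$. We choose them so that the doubles $2B$ are compactly contained in $T_{2\theta}$ and have overlap bounded independently of $N$. They also cover the sets $\Lambda_N$ of $\psi_j$ for large $j$. Apply \eqref{eq:interior} on each ball to $v_j$ minus an affine function, and let $j\to\infty$. This gives
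\begin{equation}\label{eq:one}
1\leq C\sum_Br_B^{-4}\inf_{\ell\text{ affine}}\int_{2B}|v-\ell|^2\leq C\int_{T_{2\theta}}|D^2v|^2,
\end{equation}
with $C$ independent of $N$ and $C_0$.

In Case II we have $G(D^2v,e)=0$ outside $Z$. By Lemma \ref{lem:rigid} the function $v$ is affine, which contradicts \eqref{eq:one}.

In Case I, the solution $v-m$ has zero trace, and $\|v-m\|_{W^{1,\gamma}(T_1)}\leq CC_0^{-1/2}$ by \eqref{eq:sobolev}. The box $T_1$ contains a half-ball of radius $c(L)$ about the origin. After a rotation and a dilation, Lemma \ref{lem:remove} shows that $v-m$ is Lipschitz in a smaller half-ball, so that \eqref{eq:flat} applies to it. If $\theta=\theta(L)$ is small enough, we get $\int_{T_{2\theta}}|D^2v|^2\leq C/C_0$. This contradicts \eqref{eq:one} once $C_0$ is large.
\end{proof}

Fix $R_0=12L$ and a smooth cutoff $\eta$ that equals one on $T_3$ and vanishes in $\{y>0\}\setminus T_{R_0}$, with $\|\eta\|_{C^2}\leq C(n,L)$. A product of cutoffs in $x'$ and in $x_n$ will do.

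\begin{proposition}\label{prop:apriori}
Let $\epsilon>0$. Assume that $1<p<p_n$, or that we are in Case I, or that $p_n\leq p<p_n+\epsilon_1$, where $\epsilon_1=\epsilon_1(n,L,\epsilon)>0$ is small. There are $\kappa>0$ and $C$, depending only on $n,p,L$ and $\epsilon$, such that the following holds.

Suppose that \eqref{eq:adm} holds with $R=5R_0$. Let $u,\varphi\in C^\infty(\overline T_{R_0})$ agree on $\Gamma$, and let $u$ solve \eqref{eq:reg} with $\mu>0$. Then
\begin{equation}\label{eq:apriori}
\int_{T_1}|D^2u|^2\leq\epsilon\int_{T_{R_0}}|D^2u|^2+C\|D\varphi\|^2_{W^{1,2}(T_{R_0})}+C\|Du\|^2_{L^1(T_{R_0})}.
\end{equation}
For a solution of \eqref{eq:reg} in $\overline B_3$ with $\mu>0$, the same inequality holds with $B_1$ and $B_3$ in place of $T_1$ and $T_{R_0}$, and without $\varphi$.
\end{proposition}

\begin{proof}
Put $U=u-\varphi$ and
$$\cE=\int_{T_{R_0}}|D^2u|^2,\qquad\cG=\int_{T_3}g,\qquad\cR=\int_{T_{R_0}}\big(|D^2\varphi|^2+|D\varphi|^2+|Du|^2\big).$$
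For every $t>0$ we have the interpolation inequality $\|Du\|_{L^2}^2\leq t\cE+C_t\|Du\|_{L^1}^2$ on $T_{R_0}$. So it suffices to bound the left side of \eqref{eq:apriori} by $\frac\epsilon2\cE+C\cR$.

\underline{Step 1}: Since $U=0$ on $\Gamma$, we have $\|D^2(\eta U)-\eta D^2u\|_{L^2}^2\leq C\cR$. Lemma \ref{lem:null} with $V=\eta U$ and Young's inequality give, for every $t>0$,
\begin{equation}\label{eq:F}
\int\eta^2F(D^2u)\leq(C\kappa+t)\cE+C_t\cR.
\end{equation}
If $p<p_n$, the claim now follows from Lemma \ref{lem:cordes}. In Case II the same lemma gives
\begin{equation}\label{eq:G}
\cG\leq C(\kappa+t+p-p_n)\cE+C_t\cR.
\end{equation}
In Case I we have $\cG=0$.

\underline{Step 2}: On $\Gamma$ we have $u-\ell_u=(\varphi-\ell_\varphi)-\ell_U$. By \eqref{eq:poincare} and the trace theorem,
$$\dev(u)^2\leq CA(\varphi)+C|D\ell_U|^2\beta_\psi(0,1)^2\leq CA(\varphi)+C\int_W\frac{\beta_\psi(x',4y)^2}{y^2}|DU|^2.$$
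Define
$$h:=g+|D^2\varphi|^2+\beta_\psi(x',4y)^2y^{-2}|DU|^2.$$
Fix $N$, and take $\kappa$ so small that \eqref{eq:small} gives $\beta_\psi(z,r)\leq\delta$ for $|z|<2$ and $r<1$. Apply Lemma \ref{lem:layers} and the bound for $\dev$ in the box $T(z,r)$, rescaled to unit size. With $\Lambda_N(z,r)=\{|x'-z|<\theta r,\ 2^{-N}\theta r<y<\theta r\}$ we get
\begin{equation}\label{eq:box}
\int_{\Lambda_N(z,r)}|D^2u|^2\leq\int_{T(z,r)}\big(C_0|D^2u|^2+C_Nh\big)\Big(\frac yr\Big)^\sigma.
\end{equation}

\underline{Step 3}: Integrate \eqref{eq:box} with respect to $r^{-n}\,dz\,dr$ over $|z|<2$ and $0<r<1$. A point of $T_1$ with $y<2^{-N}\theta$ belongs to $\Lambda_N(z,r)$ exactly when $|z-x'|<\theta r$ and $y/\theta<r<2^Ny/\theta$. So it receives the weight $|B_1'|\theta^{n-1}N\log2$ on the left. On the right, each point of $T_3$ receives a weight of at most $|B_1'|\int_y^\infty(y/r)^\sigma\,dr/r=|B_1'|/\sigma$. Thus
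$$\int_{T_1\cap\{y<2^{-N}\theta\}}|D^2u|^2\leq\frac CN\,\cE+C_N\int_{T_3}h,$$
with $C$ independent of $N$. The choice $f(z,r)=(\eta|DU|)(z,\psi(z)+r/4)$ in \eqref{eq:adm} gives $\int_{T_3}h\leq\cG+C\kappa^2\cE+C\cR$. By \eqref{eq:interior}, the rest of $T_1$ contributes at most $C_N(\cR+\cG)$. Altogether,
$$\int_{T_1}|D^2u|^2\leq\Big(\frac CN+C_N\kappa^2\Big)\cE+C_N(\cG+\cR).$$
We first choose $N$ large. Then, using \eqref{eq:G} in Case II, we choose $\kappa$, $t$ and $\epsilon_1$ small. This proves \eqref{eq:apriori}.

In a ball, take a cutoff $\eta\in C_0^\infty(B_3)$ that equals one on $B_2$. Then \eqref{eq:F} holds with $\kappa=0$ and $\varphi=0$, by integration by parts. The claim follows from Lemma \ref{lem:cordes} and \eqref{eq:interior}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\epsilon=\epsilon(n,L)>0$ be the constant chosen in Step 2 below, and put $\epsilon_0=\epsilon_1(n,L,\epsilon)$. By Lemma \ref{lem:three}, each of (i)--(iii) implies one of the assumptions of Proposition \ref{prop:apriori}. Let $\kappa_0$ be the resulting value of $\kappa$.

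\underline{Step 1}: Approximation. Fix a boundary point and coordinates as in Definition \ref{def:adm}. Let $B$ be a ball about the origin that lies in the coordinate neighborhood and whose radius is much smaller than $R$. Choose $\varphi_k\in C^\infty(\overline\Om)$ converging to $\varphi$ in $W^{1,p}\cap W^{2,2}$, and $U_k\in C_0^\infty(\Om)$ converging to $u-\varphi$ in $W^{1,p}$.

Put $\psi^k=\psi_{\tau_k}+L\tau_k$, so that $\psi\leq\psi^k\leq\psi+2L\tau_k$. We take $\tau_k\to0$ so small that $U_k$ vanishes near the graph of $\psi^k$ in $B$. Let $D_k=B\cap\{x_n>\psi^k(x')\}$. Let $u_k$ solve \eqref{eq:reg} in $D_k$ with $\mu=1/k$ and boundary values $\varphi_k+U_k$. Then $u_k$ is smooth up to the graph of $\psi^k$ inside $B$, and it equals $\varphi_k$ there.

Extend $u_k$ to $\Om$ by $\varphi_k+U_k$. We have $u_k-\varphi_k\in W_0^{1,p}(\Om)$, and by minimality $\limsup_k\int_\Om|Du_k|^p\leq\int_\Om|Du|^p$. The uniqueness of the minimizer and uniform convexity imply that $u_k\to u$ in $W^{1,p}(\Om)$.

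\underline{Step 2}: Absorption. Put
$$S(E)=\int_{E\cap D_k}|D^2u_k|^2,\qquad H_k=\|D\varphi_k\|^2_{W^{1,2}(\Om)}+\|Du_k\|^2_{L^1(\Om)}.$$
By Section \ref{sec:bdry}, $\psi^k$ satisfies \eqref{eq:adm} with $\kappa_0$. So there is $\theta_0=\theta_0(L)\in(0,1)$ such that
\begin{equation}\label{eq:balls}
\rho^{n+2}S(B_{\theta_0\rho}(x))\leq\epsilon\rho^{n+2}S(B_\rho(x))+CH_k\quad\text{whenever }B_\rho(x)\subset\tfrac12B.
\end{equation}
Indeed, if $x$ lies within a distance $c(L)\rho$ of the graph, we rescale \eqref{eq:apriori}. Otherwise we rescale its interior version, or the left side vanishes.

We now use a standard absorption argument, see \cite{Sim}. Let $\Theta$ be the supremum of $\rho^{n+2}S(B_\rho(x))$ over all balls with $B_{2\rho}(x)\subset\frac12B$. It is finite, since $u_k$ is smooth. Cover such a ball by $C(n,L)$ balls of radius $\theta_0\rho/2$ centered in it, and apply \eqref{eq:balls} with radius $\rho/2$. This gives $\Theta\leq C(n,L)\epsilon\Theta+CH_k$. We fix $\epsilon=1/(2C(n,L))$ and conclude that $S(\frac14B)\leq CH_k$.

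\underline{Step 3}: Passage to the limit. Letting $k\to\infty$, we obtain by weak lower semicontinuity
$$\int_{\Om\cap\frac14B}|D^2u|^2\leq C\big(\|D\varphi\|^2_{W^{1,2}(\Om)}+\|Du\|^2_{L^1(\Om)}\big).$$
The same argument, with $D_k=B$, applies to balls $B$ compactly contained in $\Om$. A finite covering and Poincar\'e's inequality give
\begin{equation}\label{eq:final}
\|Du\|_{W^{1,2}(\Om)}\leq C\big(\|D\varphi\|_{W^{1,2}(\Om)}+\|Du\|_{L^1(\Om)}\big).
\end{equation}
Finally, $\|Du\|_{L^1}\leq C\|Du\|_{L^p}\leq C\|D\varphi\|_{L^p}$ by minimality. This proves \eqref{eq:main}.\qed

\begin{remark}\label{rem:three}
If $n=3$, the maximum principle and Sobolev's inequality give $\osc u\leq\osc\varphi\leq C\|D\varphi\|_{W^{1,2}}$. Moreover, $\|Du\|_{L^1}\leq t\|D^2u\|_{L^2}+C_t\osc u$ for every $t>0$. So \eqref{eq:final} improves to $\|Du\|_{W^{1,2}(\Om)}\leq C\|D\varphi\|_{W^{1,2}(\Om)}$.
\end{remark}

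\begin{remark}\label{rem:converse}
In any dimension, the validity of \eqref{eq:main} in the unit ball implies \eqref{eq:local}. To see this, let $u$ be $p$-harmonic near $\overline B_1$. Approximate it uniformly by $p$-harmonic functions $u_j$ in $B_1$ with smooth boundary data. They belong to $W^{2,2}(B_1)$ and are uniformly Lipschitz in $B_{3/4}$. Put $J(r)=\int_{B_r}|D^2u_j|^2$. For $\frac12\leq r<R\leq\frac34$, apply \eqref{eq:main} in $B_R$ with $\varphi=\chi u_j$, where $\chi=0$ in $B_r$ and $\chi=1$ near $\partial B_R$. This gives
$$J(r)\leq C\big(J(R)-J(r)\big)+C(R-r)^{-4}.$$
Hole filling and the usual iteration \cite[Lemma 6.1]{Giu} bound $J(\frac12)$ independently of $j$.
\end{remark}

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

Let $n\geq5$, $p\geq\bar p_n$ and $\lambda=\frac{n-4}2$. We start with an explicit subsolution. Homogeneous solutions in the half-space, and bounds for their exponents, were studied in connection with $p$-harmonic measure in \cite{LMTW}.

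\begin{lemma}\label{lem:sub}
Let $b=1$ if $n\geq6$, and $b=\frac{10}9$ if $n=5$. Then $P(x)=x_n^b|x|^{-\lambda-b}$ is $p$-subharmonic in $\Rn_+$.
\end{lemma}

\begin{proof}
By homogeneity it suffices to consider $|x|=1$. Put $\tau=b^2(x_n^{-2}-1)\geq0$ and $\nu=DP/|DP|$. Differentiating $\log P$, we find $|DP|^2=(\tau+\lambda^2)P^2>0$ and
\begin{align*}
\frac{\Delta P}P&=\Big(1-\frac1b\Big)\tau+\lambda^2-b-(n-2)(\lambda+b),\\
\frac{P_{\nu\nu}}P&=\frac{(1-\frac1b)\tau^2+(2\lambda^2+\lambda-b)\tau+\lambda^3(\lambda+1)}{\tau+\lambda^2}.
\end{align*}
We have to show that $\Delta P+(p-2)P_{\nu\nu}\geq0$.

If $n\geq6$, then $b=1$ and $\lambda\geq1$. Hence $\Delta P/P=(\lambda+1)(\lambda+1-n)$ and $P_{\nu\nu}/P\geq\lambda(\lambda+1)$. It suffices that $(p-1)\lambda\geq n-1$, which is the condition $p\geq\bar p_n$.

If $n=5$, then
$$\frac{\Delta P}P=\frac\tau{10}-\frac{205}{36},\qquad\Big(\tau+\frac14\Big)\frac{P_{\nu\nu}}P=\frac{\tau^2}{10}-\frac\tau9+\frac3{16}>0.$$
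So it suffices to consider $p=43$, for which
$$\Big(\tau+\frac14\Big)\frac{\Delta P+41P_{\nu\nu}}P=\frac{21}5\tau^2-\frac{409}{40}\tau+\frac{451}{72}.$$
This is positive, because $(409/40)^2<105<4\cdot\frac{21}5\cdot\frac{451}{72}$.
\end{proof}

Fix a radial function $\phi\in C_0^\infty(B_2)$ with $0\leq\phi\leq1$ and $\phi=1$ on $B_1$.

\begin{lemma}\label{lem:half}
Let $v\in C(\overline{\Rn_+})$ be $p$-harmonic in $\Rn_+$, with $0\leq v\leq1$ and $v=\phi$ on $\{x_n=0\}$. Then $D^2v\notin L^2(\Rn_+)$.
\end{lemma}

\begin{proof}
By the strong minimum principle, $v\geq c>0$ on the closed upper unit hemisphere. Compare $v$ with $c(P-R^{-\lambda})$ in $B_R^+\setminus\overline B_1$ and let $R\to\infty$. We find that $v\geq cP$ for $|x|\geq1$.

Suppose that $D^2v\in L^2(\Rn_+)$. By Sobolev's inequalities there is an affine function $m$ such that $v-m\in L^{2n/(n-4)}(\Rn_+)$ and the trace of $v-m$ lies in $L^{2(n-1)/(n-4)}(\R^{n-1})$. As $v$ is bounded, $m$ is constant. As $\phi$ has compact support, $m=0$. But $P^{2n/(n-4)}$ is positive and homogeneous of degree $-n$, so it is not integrable at infinity. This is a contradiction.
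\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $X=W^{1,s}(\Om)\cap W^{2,2}(\Om)$. The map $\varphi\mapsto u_\varphi$ is continuous in $W^{1,p}(\Om)$. Hence the sets
$$X_M=\{\varphi\in X:u_\varphi\in W^{2,2}(\Om),\ \|D^2u_\varphi\|_{L^2(\Om)}\leq M\}$$
are closed in $X$. By Baire's theorem it suffices to show that they have empty interior. Suppose that $X_M$ contains a neighborhood of $\varphi_0$. By density we may assume that $\varphi_0\in C^\infty(\overline\Om)$. Then $u_0=u_{\varphi_0}$ is Lipschitz in $\overline\Om$.

For small $\delta>0$ and a small fixed $c>0$, put
$$t=\log(1/\delta),\qquad N=\lfloor c\,t^{-2}\delta^{2-n}\rfloor.$$
Choose points $x_1,\dots,x_N\in\partial\Om$ at mutual distances at least $2\rho$, where $\rho=c(\Om)N^{-1/(n-1)}$. Since $N\delta^{n-1}\to0$, we have $\rho/\delta\to\infty$ as $\delta\to0$. Define
$$\varphi=\varphi_0+t\delta\sum_{i=1}^N\phi\Big(\frac{x-x_i}\delta\Big).$$
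The bumps have disjoint supports. Therefore $0\leq\varphi-\varphi_0\leq t\delta$, and
$$\|D^2(\varphi-\varphi_0)\|_{L^2}^2\leq CNt^2\delta^{n-2}\leq Cc,\qquad\|D(\varphi-\varphi_0)\|_{L^s}^s\leq CNt^s\delta^n\to0.$$
So $\varphi\in X_M$ if $c$ and $\delta$ are small. Let $u=u_\varphi$. By the comparison principle, $0\leq u-u_0\leq t\delta$.

The balls $B_\rho(x_i)$ are disjoint, so $\int_{\Om\cap B_\rho(x_i)}|D^2u|^2\leq M^2/N$ for some $i$. Let $O$ be a rotation that maps the $n$th coordinate vector to the inner normal at $x_i$. The function
$$v_\delta(x)=\frac{u(x_i+\delta Ox)-u_0(x_i)}{t\delta}$$
is $p$-harmonic in a domain $\Om_\delta$, and these domains converge smoothly on compact sets to $\Rn_+$. Since $u_0$ is Lipschitz,
$$-C|x|/t\leq v_\delta\leq1+C|x|/t.$$
On $\partial\Om_\delta\cap B_{\rho/\delta}$ the function $v_\delta-\phi$ vanishes at the origin and is $C/t$-Lipschitz. Moreover,
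$$\int_{\Om_\delta\cap B_{\rho/\delta}}|D^2v_\delta|^2\leq\frac{M^2}{Nt^2\delta^{n-2}}\leq\frac{2M^2}c.$$
By the interior estimates and the usual exterior ball barriers, the $v_\delta$ are locally equicontinuous up to the boundary. A subsequence therefore converges to a function $v$ as in Lemma \ref{lem:half}, with $D^2v\in L^2(\Rn_+)$. This contradiction completes the proof.
\end{proof}

\begin{remark}
Take $\varphi_0=0$ and $t=\delta^\alpha$ with $0<\alpha<\frac12$ in this proof. Then still $N\delta^{n-1}\to0$, and the data are bounded in $C^{1,\alpha}(\overline\Om)\cap W^{2,2}(\Om)$. So for $n\geq5$ and $p\geq\bar p_n$, the estimate \eqref{eq:main} remains false if $\|\varphi\|_{C^{1,\alpha}(\overline\Om)}$ is added to its right side.
\end{remark}

\end{document}
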